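\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{{\mathbf{A}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\Qb}{{\overline{\mathbf{Q}}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fb}{{\mathfrak{b}}}
\newcommand{\fc}{{\mathfrak{c}}}
\newcommand{\fh}{{\mathfrak{h}}}
\newcommand{\iso}{\cong}
\newcommand{\lead}{\rightsquigarrow}
\newcommand{\nb}{{\bf N.B.} }
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lem}[equation]{\bf Lemma}
\newtheorem{thm}[equation]{\bf Theorem}
\newtheorem{prop}[equation]{\bf Proposition}
\newtheorem{quest}[equation]{\bf Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
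\newenvironment{pf}
{{\it Proof.}\hskip10pt}{\hfill{\it q.e.d.}\par\vskip10pt}

\title{On Murthy's Set-Theoretic Intersection Problem for Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M.\,P. Murthy asked whether every local complete intersection in affine
space is a set-theoretic complete intersection.
Ferrand, Szpiro and Mohan Kumar proved this for curves in the 1970s.
For surfaces it has been known only under additional hypotheses,
even when the surface is smooth and lies in $\C^4$.
We prove it for all surfaces, in every codimension and over every
algebraically closed field.
The proof solves a version of Oka's extra-zero problem on the normal
bundle, by means of a new family of multiple structures.
\end{abstract}

\section{Introduction.}

Throughout, $k$ is an algebraically closed field.
The following problem goes back to Murthy \cite{mu};
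see \cite{mz} for a recent account.
\smallskip

{\it
{\bf Murthy's Problem.}
Let $Y\subset\A^n_k$ be a local complete intersection of pure
codimension $r$. Is $Y$, as a set, the common zero locus of $r$
polynomials?
}
\smallskip

If so, $Y$ is called a {\it set-theoretic complete intersection}.
The answer is affirmative for curves.
For surfaces the classical construction meets an obstruction in the
group of zero-cycles, and the known results restrict the field, the
codimension or the Chern classes (see \S2).
We settle the case of surfaces.

\begin{thm}
\label{main}
Let $Y\subset\A^n_k$ be a closed subscheme of pure dimension two which
is a local complete intersection.
Then $Y$ is a set-theoretic complete intersection.

In particular, every smooth algebraic surface in $\C^4$ is the
intersection of two algebraic hypersurfaces.
\end{thm}

Our starting point is the treatment of Oka's extra-zero problem by
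Abe, Hamano and Noguchi \cite{ahn}.
There one looks for a function on a Stein space whose zeros are a given
divisor and an {\it extra-zero} disjoint from it.
They show that the problem is decided on the divisor itself, by its
normal bundle.
We carry this reduction over to higher codimension, and allow the
given subvariety to appear with multiplicity.

\begin{thm}
\label{extra}
Let $X=\Spec A$ be a smooth affine variety over $k$.
Let $Y=V(I)$ be a local complete intersection in $X$ of pure dimension
two and of codimension $r\geq2$.
If $r=2$, assume that $I/I^2$ has a free direct summand of rank one.
Then there is an ideal $J\subset A$ such that $\sqrt J=\sqrt I$ and
$J/J^2$ is generated by $r$ elements.

In particular, there are $f_1,\dots,f_r\in A$ and a closed set
$W\subset X$ with
$$
\{f_1=\dots=f_r=0\}=Y\cup W,\qquad Y\cap W=\emptyset .
$$
\end{thm}

On $X=\A^n_k$ the assumption for $r=2$ always holds, and a theorem of
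Boraty\'nski removes the extra-zero $W$. This gives Theorem \ref{main}.
\smallskip

\nb Some assumption is needed for $r=2$.
If $Y$ is smooth and connected and such $f_1,f_2$ exist, then by the
self-intersection formula the second Chern class of the normal bundle
is torsion.
\smallskip

The new ingredient is Proposition \ref{key}.
It gives a multiple structure on the zero section of a bundle of rank
two with an arbitrary second Chern class.
This structure is curvilinear outside a principal divisor, and the
divisor can be taken disjoint from any prescribed curve.
Because of this disjointness we can twist the structure by line bundles
without any condition on their intersection products.
We deduce the theorems from the proposition in \S3, and prove the
proposition by explicit examples in \S4.
Murthy's Problem in dimension three or more is not settled here
(see \S5).

\section{Earlier results.}

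We first review what was known.

\begin{enumerate}
\item
Ferrand \cite{fe} and Szpiro \cite{sz} solved the problem for curves in
$\A^3$, and Mohan Kumar \cite{mk} for curves in $\A^n$.
The method is to thicken $Y$ along an invertible quotient of $I/I^2$.
In positive characteristic Cowsik and Nori \cite{cn} treated all curves
by means of the Frobenius map.
\item
Boraty\'nski \cite{bo1} solved the problem when $I/I^2$ is free.
In \cite{bo2} he reduced it, for smooth $Y$, to the zero section of the
normal bundle.
\item
On a surface in $\A^4$ the invertible quotient required in (i) need not
exist. For smooth $Y$ the obstruction is the zero-cycle $c_1(Y)^2$.
Bloch, Murthy and Szpiro \cite{bms} solved the problem for surfaces in
$\A^4$ over the algebraic closure of a finite field, where such
zero-cycles vanish.
L. Mandal and Zinna \cite{mz} study other four-dimensional ambient
spaces over the same fields.
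\item
In positive characteristic, the bounds of Lyubeznik \cite{ly} cover
surfaces in $\A^n$ for $n\geq6$.
\end{enumerate}

Next we state the theorems to be used.
Projective modules are always finitely generated and of constant rank.

\begin{thm}
\label{tools}
\begin{enumerate}
\item
{\rm (Serre; see \cite{ba})}
Over a Noetherian ring of dimension $d$, a projective module of rank
$>d$ has a free direct summand of rank one.
\item
{\rm (Suslin \cite{su}; cf.\ Murthy--Swan \cite{ms})}
Over a finitely generated $k$-algebra of dimension $d$, stably
isomorphic projective modules of rank $\geq d$ are isomorphic.
\item
{\rm (Boraty\'nski \cite{bo1})}
If $J$ is an ideal of a polynomial ring over $k$ and $J/J^2$ is
generated by $r$ elements, then $V(J)$ is the zero set of $r$
polynomials.
\item
{\rm (Milnor \cite{mi}, \S6)}
If $U=U_1\times_{U_0}U_2$ with both ring maps $U_i\to U_0$ surjective,
there is an exact sequence
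$K_2(U_0)\to K_1(U)\to K_1(U_1)\oplus K_1(U_2)$.
\item
{\rm (Garland \cite{ga}, Bass--Tate \cite{bt})}
$K_2(\Qb)=0$.
\end{enumerate}
\end{thm}

We also use two standard facts from \cite{ba}.
A matrix of determinant one over a polynomial or Laurent polynomial
ring over a field is trivial in $K_1$.
A finitely generated module of finite projective dimension has a class
in $K_0$, an automorphism of it has a class in $K_1$, and both classes
are additive in exact sequences.

\section{Proofs.}

\hskip12pt{\bf (a) Reduction to the conormal module.}
Let $A$ and $I$ be as in Theorem \ref{extra}.
The ring $R=A/I$ is Cohen--Macaulay of pure dimension two.
Let $B$ be the $I$-adic completion of $A$ and put $\fa=IB$.
Then $B$ is regular and $B/\fa=R$.

Reduction modulo $\fa$ is a bijection on isomorphism classes of
projective modules. We therefore identify $K_0(B)$ with $K_0(R)$, and
apply Theorem \ref{tools} (i), (ii) over $B$ with $d=2$.
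Every maximal ideal of $B$ contains $\fa$, so surjectivity and
comaximality can be tested over $R$.
A sequence in $B$ which is regular on $R$ is regular on $B$, because
$\fa$ is locally generated by a regular sequence and regular sequences
in a Noetherian local ring may be permuted.

For projective $B$-modules $P,P'$ of equal rank we write
$$
P\lead P'
$$
if for every linear map $\chi:P\to\fa$ there is a linear map
$\chi':P'\to\fa$ such that the ideals $\chi(P)$ and $\chi'(P')$ have
the same radical.
This relation is transitive and compatible with direct sums.
For an invertible module $L$ and $j\geq1$ we have $L\lead L^j$,
where $L^j=L^{\otimes j}$.

Let $P$ be the lift of $I/I^2$ to $B$.
To prove Theorem \ref{extra} it suffices to show that
\begin{equation}
\label{goal}
P\lead B^r .
\end{equation}
Indeed, $P$ maps onto $\fa$, so \eqref{goal} gives an ideal $J_B$ with
$r$ generators and $\sqrt{J_B}=\sqrt\fa$.
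Let $J$ be its inverse image in $A$.
As $J_B$ contains a power of $\fa$, we have $\sqrt J=\sqrt I$ and
$J/J^2=J_B/J_B^2$.
If $f_1,\dots,f_r$ generate $J$ modulo $J^2$, they generate $J$ near
$Y$. Their remaining zeros thus form a closed set disjoint from $Y$.

Let $E$ be a projective $B$-module of rank two.
Let $S(E)$ be its symmetric algebra and $S_+$ the ideal generated by
$E$. By a {\it thickening} of $E$ we mean an ideal $\cJ\subset S_+$
which contains a power of $S_+$, and for which
$$
E'=\cJ/S_+\cJ
$$
is projective of rank two over $B$.
We choose a linear section $\Phi:E'\to\cJ$, and denote by
$\Phi_1:E'\to E$ its component of degree one.
\smallskip

\nb Conversely, let $\Phi:E'\to S_+$ be linear, with $E'$ projective of
rank two. Suppose that at every geometric point of $\Spec B$ the
polynomials in $\Phi(E')$ vanish simultaneously only at the origin.
Then the ideal $\cJ$ which they generate has radical $S_+$, and its two
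local generators form a regular sequence.
So $\cJ$ is a thickening with $\cJ/S_+\cJ\iso E'$.

\begin{lem}
\label{transfer}
Let $\cJ$ be a thickening of $E$, and let $P$ be projective.
Let $\pi:P\to E$ be a linear map such that
$(\pi,\Phi_1):P\oplus E'\to E$ is surjective, with kernel $P'$.
Then $P\lead P'$. In particular, $E\lead E'$.
\end{lem}
\begin{pf}
A linear map $\psi:E\to\fa$ extends to an algebra map $S(E)\to B$,
which we also call $\psi$.
By Nakayama's lemma $\psi\Phi(E')=\psi(\cJ)$.
Hence $\psi\Phi(E')$ and $\psi(E)$ have the same radical.

Let $\chi:P\to\fa$ be given and put $\fc=\chi(P)$.
Choose a section $\sigma=(\sigma_1,\sigma_2)$ of $(\pi,\Phi_1)$.
Since $\Phi-\Phi_1$ has only terms of degree $\geq2$, the map
$$
\psi\longmapsto\chi\sigma_1-\psi(\Phi-\Phi_1)\sigma_2
$$
is an $\fa$-adic contraction of the complete module $\Hom(E,\fc)$.
Let $\psi$ be its fixed point, and set
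$$
\Xi=(\chi-\psi\pi,\;-\psi\Phi):P\oplus E'\longrightarrow\fc .
$$
Then $\Xi\sigma=\chi\sigma_1-\psi-\psi(\Phi-\Phi_1)\sigma_2=0$,
so $\Xi(P')$ is the whole image of $\Xi$.
Its radical contains $\psi\Phi(E')$, hence $\psi(E)$, hence $\chi(P)$.
Thus $\chi'=\Xi|_{P'}$ is as required.
For the last assertion take $P=E$ and $\pi=\mathrm{id}$.
\end{pf}

{\bf (b) Zero-cycles.}
Let $SK_0(R)\subset K_0(R)$ be the group of classes of rank zero and
trivial determinant.
The letter $\fh$ will denote an ideal of $R$ with $\dim R/\fh\leq1$;
we allow $\fh=R$. Such an ideal contains a non-zero-divisor.
The next lemma is of a familiar kind (cf.\ \cite{ms}).

\begin{lem}
\label{cycles}
Let $\varepsilon\in SK_0(R)$.
\begin{enumerate}
\item
There are a projective $R$-module $E$ with $[E]=2+\varepsilon$ and
$\bigwedge^2E=R$, and elements $x,y\in E$, with these properties:
$t=x\wedge y$ is a non-zero-divisor and a unit modulo $\fh$, and
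$\cN=E/(Rx+Ry)$ is an invertible $R/t$-module.
In particular $\varepsilon=[\cN]$.
\item
For a non-zero-divisor $t$, the map $\cL\mapsto[\cL]$ is a homomorphism
$\Pic(R/t)\to SK_0(R)$.
Both groups are divisible by every integer invertible in $k$.
\item
The product of $\varepsilon$ with any class of rank zero vanishes.
\end{enumerate}
\end{lem}
\begin{pf}
(i) By Serre's theorem $E$ exists, and $E/\fh E$ is free.
Lift a basis of $E/\fh E$ to a pair $(x,y)$, and add a general
$k$-linear combination of generators of $\fh(E\oplus E)$.
These generate the bundle $E\oplus E$ of rank four outside $V(\fh)$.
Hence $x$ and $y$ have no common zero, and $t$ vanishes identically on
no component of $Y$.
Locally the map $(x,y):R^2\to E$ is then equivalent to $\diag(1,t)$.

(ii) The Fitting ideal of $\cL$ is $(t)$, so $[\cL]\in SK_0(R)$.
Since $\dim R/t\leq1$, we have
$\cL\oplus\cL'\iso(\cL\otimes\cL')\oplus R/t$, and $[R/t]=0$.
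This proves additivity.
If $j$ is invertible in $k$, then $H^2_{\text{\'et}}(\Spec R/t,\mu_j)=0$,
so $\Pic(R/t)$ is $j$-divisible by the Kummer sequence.
By (i), so is $SK_0(R)$.

(iii) If $Q$ is projective of rank $j\geq1$, then
$Q\otimes\cN\iso(\det Q\otimes\cN)\oplus\cN^{\oplus(j-1)}$.
By (ii),
$[Q]\varepsilon=j\varepsilon+[\det Q/t\det Q]=j\varepsilon$.
\end{pf}

We set
$$
q=p^2\quad\mbox{if }\operatorname{char}k=p>0,\qquad
q=9\quad\mbox{if }\operatorname{char}k=0 .
$$
In both cases $q-1$ is invertible in $k$.
The following is proved in \S4.

\begin{prop}
\label{key}
For every $\varepsilon\in SK_0(R)$ and every $\fh$, there are a
projective $B$-module $E$ of rank two, a thickening $\cJ$ of $E$, and
an element $s\in B$ such that:
\begin{enumerate}
\item
$[E]=2+\varepsilon$ and $[E']=2+q\varepsilon$;
\item
$s$ is a non-zero-divisor on $R$ and a unit in $R/\fh$;
\item
over $B_s$ the module $E$ has a basis $x,y$ for which
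$$
\cJ=(y-\varphi(x),\,x^q),\qquad\varphi\in x^2B_s[x].
$$
\end{enumerate}
\end{prop}

{\bf (c) Proof of Theorem \ref{extra} for $r\geq3$.}
The first step is Ferrand's.
Put $L=(\det P)^{-1}$.
Serre's theorem applied to $P\otimes L^{-1}$ gives $P\iso P_0\oplus L$.
So $P\lead P_0\oplus L^2$, and the latter has trivial determinant.
We may therefore assume that $\det P$ is trivial.

By Lemma \ref{cycles} there is $\varepsilon\in SK_0(R)$ with
$(q-1)\varepsilon=r-[P]$.
Take $E,\cJ,s$ from Proposition \ref{key}, with $\fh=R$.
Let $\pi$ be a general $k$-linear combination of generators of
$\Hom(P,E)$. We claim that $(\pi,\Phi_1)$ is surjective.

At a point of $Y$ where $s\neq0$, the image of $\Phi_1$ contains $y$.
So surjectivity fails there only for a set of $\pi$ of codimension
$r>2$.
The remaining points form a set of dimension at most one.
At each of them $\pi$ itself is surjective outside a set of codimension
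$r-1>1$. Counting dimensions proves the claim.

Lemma \ref{transfer} now gives $P\lead P'$ with
$$
[P']=[P]+[E']-[E]=[P]+(q-1)\varepsilon=r .
$$
By Theorem \ref{tools} (ii), $P'$ is free. This is \eqref{goal}.
\smallskip

{\bf (d) Proof of Theorem \ref{extra} for $r=2$.}
By assumption $P\iso M^{-1}\oplus B$ for an invertible module $M$.
Hence $P\lead M^{1-q}\oplus B$.
Put $\mu=[M]-1$. Then $\mu^2\in SK_0(R)$, and $\mu^3=0$ by
Lemma \ref{cycles} (iii). It follows that
\begin{align}
\label{eps}
\varepsilon:=[M^{1-q}]+1-[M]-[M^{-q}]
 &=-([M]-1)(1-[M^{-q}])=-q\mu^2,\\
\label{eps2}
[M^q]+[M^{-q}]-2&=([M^q]-1)(1-[M^{-q}])=q^2\mu^2 .
\end{align}

Choose sections of $M^{q+1}$ and $M^{-q}$ which vanish identically on
no component of $Y$. Let $D_1$ and $D_2$ be their divisors on
$\Spec B$, and put $D=D_1+D_2$. Thus
$$
\cO(D)\iso M,\qquad\cO(D_2)\iso M^{-q}.
$$
Apply Proposition \ref{key} to $\varepsilon$ and to the ideal $\fh$ of
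$D\cap Y$.
Then $D$ is disjoint from $\{s=0\}$.
So $\Spec B$ is covered by $\Spec B_s$ and the complement of $D$.

We define a module $\tilde E\supset E$ and an ideal
$\tilde\cJ\subset S(\tilde E)$ on this covering.
Outside $D$ they are $E$ and $\cJ$.
On $\Spec B_s$ we set
$$
\tilde E=\cO(D)\,x\oplus\cO(D_2)\,y .
$$
If $h_1,h_2$ are local equations of $D_1,D_2$, then
$\tilde x=x/(h_1h_2)$ and $\tilde y=y/h_2$ form a basis of $\tilde E$,
and we set
\begin{equation}
\label{twist}
\tilde\cJ=\bigl(\tilde y-h_2^{-1}\varphi(h_1h_2\tilde x),\;
\tilde x^{\,q}\bigr).
\end{equation}
The first generator has regular coefficients, since $x^2$ divides
$\varphi$.
The two generators equal $(y-\varphi(x))/h_2$ and $x^q/(h_1h_2)^q$.
Hence the definitions agree on the overlaps, and $\tilde\cJ$ is a
thickening of $\tilde E$.
The same formulas show that $E'\subset\tilde E'$ and
$$
\tilde E/E\iso\cO(D)/\cO\oplus\cO(D_2)/\cO,\qquad
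\tilde E'/E'\iso\cO(qD)/\cO\oplus\cO(D_2)/\cO .
$$
By \eqref{eps} and \eqref{eps2} we obtain
\begin{align*}
[\tilde E]&=\varepsilon+[M]+[M^{-q}]=[M^{1-q}]+1,\\
[\tilde E']&=q\varepsilon+[M^q]+[M^{-q}]=2 .
\end{align*}
Theorem \ref{tools} (ii) and Lemma \ref{transfer} give
$$
P\lead M^{1-q}\oplus B\iso\tilde E\lead\tilde E'\iso B^2 ,
$$
which is \eqref{goal}.
\smallskip

{\bf (e) Proof of Theorem \ref{main}.}
Let $A$ be the coordinate ring of $\A^n_k$ and $I$ the ideal of $Y$.
The case $n\leq3$ is clear, since $A$ is factorial.

Let $n=4$.
The $A$-module $R$ has a finite free resolution whose ranks have
alternating sum zero.
After tensoring with $R$, its homology modules are the projective
modules $\bigwedge^i(I/I^2)$. Therefore
$$
1-[I/I^2]+[\det(I/I^2)]=0\quad\mbox{in }K_0(R).
$$
By Theorem \ref{tools} (ii), $I/I^2\iso R\oplus\det(I/I^2)$.

Thus Theorem \ref{extra} applies for every $n\geq4$, and
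Theorem \ref{tools} (iii) completes the proof.

\section{Examples of thickenings.}

In this section we prove Proposition \ref{key}.
We fix $\varepsilon$ and $\fh$.
\smallskip

{\bf (a) Positive characteristic.}
Take $E,x,y$ from Lemma \ref{cycles} (i).
Lift them to $B$, together with the trivialization of $\bigwedge^2E$,
and put $s=t=x\wedge y$.
Let $E'=F^*E$ be the Frobenius pull-back. The formula
$$
\Phi(1\otimes v)=v^p-(v\wedge y)^p\,y\qquad(v\in E)
$$
defines a linear map $E'\to S_+$.
The ideal $\cJ$ generated by its image contains $y^p$, and hence
$v^{p^2}$ for every $v\in E$. So $\cJ$ is a thickening.
Over $B_s$ we have
$$
\cJ=(y^p,\;x^p-t^py)=(y-t^{-p}x^p,\;x^{p^2}).
$$

Over $R$, the map $R^2\to F^*E$ induced by $(x,y)$ is injective.
Its cokernel is an invertible $R/t^p$-module, whose reduction modulo
$t$ is $\cN^p$.
Filtering by powers of $t$ and using Lemma \ref{cycles} (ii), we get
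$$
[E']=2+p[\cN^p]=2+p^2\varepsilon .
$$
This proves Proposition \ref{key} in positive characteristic.
\smallskip

{\bf (b) Characteristic zero.}
Now $\Qb\subset k$.
We replace the Frobenius map by a pencil of binary cubics, and then add
terms of lower degree to make it curvilinear outside a divisor.
Over an algebraically closed field every punctual subscheme of the
plane is a limit of curvilinear ones (Brian\c con \cite{br}).
Here the deformation has to be rational over the base.
We shall construct a pencil for which this is the case.

We begin with two lemmas.
The first is classical apolarity, and the second is an application of
Milnor's patching.

\begin{lem}
\label{apolar}
Let $E$ be a projective $B$-module of rank two with
$[E]=2+\varepsilon$.
Let $\eta:S^4E\to B$ be a linear map such that the pairing
$(v,w)\mapsto\eta(vw)$ on $S^2E$ is perfect. Then
$$
E'=\{v\in S^3E\,;\;\eta(vE)=0\}
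$$
is a direct summand of $S^3E$ of rank two, and $[E']=2+9\varepsilon$.
At each geometric point the cubics in $E'$ have no common linear
factor.
\end{lem}
\begin{pf}
We first work at a geometric point.
If the map $S^3E\to E^\vee$ given by $\eta$ were not surjective, some
$\ell\neq0$ in $E$ would satisfy $\eta(\ell S^3E)=0$.
Then $\ell^2$ would be orthogonal to $S^2E$, which is impossible.
So $E'$ is a direct summand of rank two.
If $E'=\ell V$ at some point, then the planes $\ell E$ and $V$ would be
orthogonal in the three-dimensional space $S^2E$.
This is impossible as well.

Since $\det E$ is trivial, $E^\vee\iso E$ and $[S^3E]=[E]^3-2[E]$.
As $\varepsilon^2=0$, we get $[E']=[E]^3-3[E]=2+9\varepsilon$.
\end{pf}

\begin{lem}
\label{lift}
Let $\fb\subset R$ be an ideal containing a non-zero-divisor $\lambda$.
If $G\in SL_2(R/\fb)$ is trivial in $K_1(R/\fb)$, then $G$ lifts to
$SL_2(R)$.
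The lift can be chosen so that both entries of its first row are
non-zero-divisors.
\end{lem}
\begin{pf}
The ring $R\times_{R/\fb}R$ is a finitely generated $k$-algebra of
dimension two.
Patching two copies of $R^2$ along $G$ gives a projective module of
rank two over it (\cite{mi}, \S2).
This module is stably free, since $G$ is stably elementary and
elementary matrices lift to $R$.
So it is free by Theorem \ref{tools} (ii).
A basis gives $G_1,G_2\in GL_2(R)$ with $G\equiv G_2G_1^{-1}$ modulo
$\fb$.
Dividing one row of $G_2G_1^{-1}$ by the determinant, we get a lift in
$SL_2(R)$.

Finally, add $\alpha\lambda$ times the first column to the second, and
then $\beta\lambda$ times the second column to the first, with
$\alpha,\beta\in k$ general.
Then neither entry of the first row vanishes identically on a component
of $Y$.
\end{pf}

{\bf (1) (A loop of binary quartics)}
To a matrix $G=(g_{ij})$ of determinant one over a $\Qb$-algebra we
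attach
$$
c=2g_{11}g_{12},\qquad d=g_{11}g_{22}+g_{12}g_{21},\qquad
c'=2g_{21}g_{22}.
$$
These satisfy $cc'=d^2-1$.
They do not change when $G$ is multiplied on the right by
$\diag(\xi,\xi^{-1})$.
We define a linear form $\eta_G$ on quartics in $x_0,y$ by
\begin{equation}
\label{moments}
\bigl(\eta_G(x_0^jy^{4-j})\bigr)_{j=0,\dots,4}=(1,\;0,\;c,\;d,\;c'+c^2).
\end{equation}
The determinant of its pairing on quadrics is
\begin{equation}
\label{hankel}
\det\begin{pmatrix}1&0&c\\0&c&d\\c&d&c'+c^2\end{pmatrix}=cc'-d^2=-1 .
\end{equation}

Consider the matrix
$$
\Gamma(u)=\begin{pmatrix}u-1&-\frac12(u+1)\\[2pt]
1+2u-2u^2&u^2+u-\frac12\end{pmatrix}\in SL_2(\Q[u]).
$$
For it we have $c=1-u^2$, $d=2u^3-3u$ and $c'+c^2=6u^2-3u^4$.
With $\ell=x_0+uy$ this gives
\begin{equation}
\label{double}
\begin{aligned}
\eta_{\Gamma(u)}(\ell^3y)&=d+3uc+u^3=0,\\
\eta_{\Gamma(u)}(\ell^4)&=(c'+c^2)+4ud+6u^2c+u^4=0 .
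\end{aligned}
\end{equation}
Let $\rho^2=3/2$ and $\kappa=(1-\rho)/(1+\rho)$.
Comparing entries, we find
\begin{equation}
\label{loop}
\Gamma(\rho)=\Gamma(-\rho)\diag(\kappa,\kappa^{-1}).
\end{equation}
Thus $u=\rho$ and $u=-\rho$ give the same quartic, with two different
double roots $\ell$.
\smallskip

{\bf (2) (Two principal curves)}
By Lemma \ref{cycles} we can write $\varepsilon=2[\cL]$.
Here $\cL$ is an invertible module over $R/t_1$, and $t_1\in R$ is a
non-zero-divisor which is a unit modulo $\fh$.
Lift $\cL$ to the Cohen--Macaulay ring $\bar R=R/t_1^2$.
Choose sections
$$
s_0\in\cL^2,\qquad s_1,s_2\in\cL^{-1}
$$
whose zero schemes $Z_0,Z_1,Z_2\subset\Spec\bar R$ are finite and
mutually disjoint.
Put $t_2=s_0s_1s_2\in\bar R$; it is a non-zero-divisor.
Choose $\xi\in\bar R$ whose images in the three corresponding factors
of $\bar R/t_2^2$ are the constants
$$
\xi_0=1,\qquad\xi_1=\kappa,\qquad\xi_2=\kappa^{-1}.
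$$
Complete the row $(\xi,t_2)$ to a matrix
$G_0=\left(\begin{smallmatrix}\xi&t_2\\v&w\end{smallmatrix}\right)
\in SL_2(\bar R)$.

We claim that $G_0$ is trivial in $K_1(\bar R)$.
It preserves $t_2\bar R\oplus\bar R\subset\bar R^2$, and acts there by
$\left(\begin{smallmatrix}\xi&1\\vt_2&w\end{smallmatrix}\right)$,
which is a product of elementary matrices.
So the class of $G_0$ is that of multiplication by $\xi$ on
$$
\bar R/t_2=\cO_{Z_0}\oplus\cO_{Z_1}\oplus\cO_{Z_2}.
$$
The first summand contributes nothing.
Each of the other two has a resolution
$0\to\cL\to\bar R\to\cO_{Z_i}\to0$, on which the constant $\xi_i$ acts.
Since $\xi_1\xi_2=1$, their contributions cancel. This proves the claim.

Apply Lemma \ref{lift} to $R/t_1^2\fh=\bar R\times R/\fh$, taking $G_0$
on the first factor and
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on the
second.
We obtain lifts $\xi,t_2\in R$ such that $t_2$ is a non-zero-divisor,
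$t_2$ is a unit modulo $\fh$, and {\it $\xi$ is a unit modulo $t_2$}.

Now lift $t_1,t_2,\xi$ to $B$, and put $t=t_1t_2$.
As $t_2$ is a non-zero-divisor modulo $t_1^2$, we have
$t_1^2B\cap t_2^2B=t^2B$. Hence
\begin{equation}
\label{fibre}
B/t^2=B/t_1^2\times_{B/(t_1^2,t_2^2)}B/t_2^2 .
\end{equation}
By lifting idempotents, $B/(t_1^2,t_2^2)=B_0\times B_1\times B_2$,
where $B_j$ corresponds to $Z_j$.
Changing $\xi$ by an element of $\fa$, we may assume that its image in
$B_j$ is exactly $\xi_j$. It remains a unit modulo $t_2$.
We also choose $\theta\in B$ whose image in $B_j$ is the integer $j$.
\smallskip

{\bf (3) (A quartic on $B^2$)}
Choose $u_1,u_2\in\Qb[T]$ with the values
$$
u_1:\ \rho,\ \rho,\ -\rho,\qquad\qquad u_2:\ \rho,\ -\rho,\ \rho
$$
at $T=0,1,2$, respectively. Let
$$
U=\{(F_1,F_2)\in\Qb[T]\times\Qb[T,V^{\pm1}]\,;\;
F_1(j)=F_2(j,\xi_j),\ j=0,1,2\}.
$$
By \eqref{loop}, the pair
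$$
\bigl(\Gamma(u_1),\;\Gamma(u_2)\diag(V,V^{-1})\bigr)
$$
is an element of $SL_2(U)$.
Both of its components are trivial in $K_1$.
By Theorem \ref{tools} (iv) and (v), it is trivial in $K_1(U)$.

By \eqref{fibre}, the substitution $T=\theta$, $V=\xi$ defines a ring
map $U\to B/t^2$.
We get a matrix $\bar G\in SL_2(B/t^2)$ which is trivial in $K_1$.
Apply Lemma \ref{lift} to $R/t^2\fh=R/t^2\times R/\fh$, taking the
image of $\bar G$ on the first factor and
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on the
second.
The resulting matrix over $R$ and the matrix $\bar G$ have a common
lift to $B$, since $B\to R\times_{R/t^2}B/t^2$ is surjective.
Dividing its second row by its determinant, we obtain $G\in SL_2(B)$.

From now on $c,d,c'$ and $\eta=\eta_G$ refer to this matrix.
By construction $c$ is a non-zero-divisor on $R$ and a unit in $R/\fh$.
Put $\ell_i=x_0+u_i(\theta)y\in B^2$. By \eqref{double},
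\begin{equation}
\label{cong}
\eta(\ell_i^4)\equiv\eta(\ell_i^3y)\equiv0\pmod{t_i^2},\qquad i=1,2 .
\end{equation}

{\bf (4) (The module $E$)}
Set
$$
E_i=B\ell_i\oplus Bt_iy\subset B^2,\qquad E=E_1\cap E_2 .
$$
We describe $E$ at each maximal ideal of $B$.
If $t_1$ or $t_2$ is a unit there, then $E=E_2$ or $E=E_1$.
At a point of $Z_0$ we have $u_1(\theta)\equiv u_2(\theta)$ modulo
$(t_1,t_2)$.
So there is a local element $u$ with $u\equiv u_i(\theta)$ modulo $t_i$
for $i=1,2$, and $E$ has the basis $x_0+uy,\ ty$.
At a point of $Z_1\cup Z_2$ the vectors $\ell_1,\ell_2$ form a basis of
$B^2$, and $E$ has the basis $t_2\ell_1,\ t_1\ell_2$.
Thus $E$ is projective, and the inclusion $E\subset B^2$ has
determinant $t$ up to a unit.

We have an exact sequence
$$
0\to E\to E_1\oplus E_2\to B^2\to
B/\bigl(t_1,t_2,u_1(\theta)-u_2(\theta)\bigr)\to0 .
$$
The last term is the factor of $B/(t_1,t_2)$ corresponding to $Z_0$.
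Since $t_1,t_2$ is a regular sequence on $R$ there, the class of this
term in $K_0(R)$ is that of the cokernel of $s_0:\cL^{-2}\to R/t_1$.
Here $\cL$ is again taken over $R/t_1$. Hence
$$
[E]=2-[\cL^{-2}]=2+2[\cL]=2+\varepsilon .
$$

By \eqref{cong} we have $\eta(S^4E_i)\subset t_i^2B$, and so
$\eta(S^4E)\subset t^2B$.
Thus $t^{-2}\eta$ is a linear map $S^4E\to B$.
Passing from $B^2$ to $E$ multiplies the determinant \eqref{hankel} by
$t^6$, and dividing $\eta$ by $t^2$ multiplies it by $t^{-6}$.
So the pairing defined by $t^{-2}\eta$ on $S^2E$ is perfect.
Lemma \ref{apolar} gives $E'\subset S^3E$ with $[E']=2+9\varepsilon$.
\smallskip

{\bf (5) (The curvilinear deformation)}
We use a classical pencil of plane cubics with a single base point
(cf.\ \cite{be}):
\begin{equation}
\label{pencil}
f=yz^2-x^2z-bxy^2,\qquad g=xyz-x^3-by^3,\qquad b\neq0 .
\end{equation}
Every point of $\{g=0\}$ other than $(0:0:1)$ is of the form
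$(\tau:\tau^2:1+b\tau^3)$ with $\tau\neq0$, and there
$f=b^2\tau^8\neq0$.
So the two cubics meet only at $(0:0:1)$.
By B\'ezout's theorem their intersection multiplicity there is $9$.

Over $B_{tc}$ we have $E=B_{tc}^2$. Put
$$
a=-(d+1),\qquad b=c^3,\qquad x=cx_0+ay .
$$
Then $x,y$ is a basis of $E$ over $B_{tc}$.
From \eqref{moments} and $cc'=a^2+2a$, the values
$m_j=\eta(x^jy^{4-j})$ for $j=0,\dots,4$ are
$$
1,\quad a,\quad a^2+b,\quad a^3+2ab-b,\quad a^4+3a^2b-2ab+b^2 .
$$
For $j=0,1$ they satisfy
\begin{equation}
\label{rec}
m_{j+3}=am_{j+2}+bm_{j+1}-bm_j,\qquad
m_{j+2}=(a-1)m_{j+1}+(a+b)m_j .
\end{equation}

Substitute $z=1+ax+by$ in \eqref{pencil}, and let $f_j,g_j$ be the
components of degree $j$ in $x,y$.
There are no constant terms, $f_1=y$, and
\begin{align*}
g_3&=-x^3+ax^2y+bxy^2-by^3,\\
f_3-ag_3&=-by\bigl(x^2-(a-1)xy-(a+b)y^2\bigr).
\end{align*}
By \eqref{rec} both cubics lie in $E'$.
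They are independent at every point of $\Spec B_{tc}$, so $f_3,g_3$ is
a basis of $E'$ over $B_{tc}$.
Define $\Psi_j:E'\to S^jE$ over $B_{tc}$ by $f_3\mapsto f_j$ and
$g_3\mapsto g_j$. Thus $\Psi_3$ is the inclusion.

Choose $s=(tc)^N$ with $N\geq1$ so large that $s\Psi_2$ and $s^2\Psi_1$
are defined over $B$ and divisible by $tc$. Set
$$
\Phi=\Psi_3+s\Psi_2+s^2\Psi_1:E'\longrightarrow S_+ ,
$$
and let $\cJ$ be the ideal generated by its image.

At a geometric point where $tc=0$ we have $\Phi=\Psi_3$.
By Lemma \ref{apolar} the only common zero is then the origin.
Over $B_s=B_{tc}$ the ideal $\cJ$ is generated by
$$
\hat f=f(x,y,s+ax+by),\qquad\hat g=g(x,y,s+ax+by),
$$
and again the only common zero is the origin.
Hence $\cJ$ is a thickening, and (i) and (ii) of
Proposition \ref{key} hold.

For (iii), regard $a,b,s$ as variables and work over the reduced ring
$\Lambda=\Q[a,b^{\pm1},s^{\pm1}]$.
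The linear term of $\hat f$ is $s^2y$.
So in $\Lambda[[x,y]]$ we have $(\hat f)=(y-\hat\varphi(x))$ with
$\hat\varphi\in x^2\Lambda[[x]]$.
At every geometric point of $\Spec\Lambda$, the series
$\hat g(x,\hat\varphi(x))$ has order exactly $9$.
It is therefore $x^9$ times a unit.
Let $\varphi$ be the truncation of $\hat\varphi$ in degrees $\leq8$.
Since $\cJ$ contains a power of $S_+$, we conclude that
$$
\cJ=(y-\varphi(x),\,x^9)\quad\mbox{over }B_s .
$$
This completes the proof of Proposition \ref{key}, and with it the
proofs of Theorems \ref{main} and \ref{extra}.

\section{Further questions.}

\hskip12pt{\bf (a)}
Let $Y\subset\C^4$ be a smooth surface.
The ideal $J$ constructed in \S3 (d) has multiplicity $(q-1)q=72$ along
$Y$. Small multiplicities were studied in \cite{bo2}.

\begin{quest}
What is the least multiplicity that suffices for every smooth surface
in $\C^4$?
\end{quest}

{\bf (b)}
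The hypothesis that $k$ is algebraically closed enters mainly through
Suslin's cancellation theorem and the divisibility of $SK_0(R)$.

\begin{quest}
Does Theorem \ref{main} hold over an arbitrary field?
\end{quest}

{\bf (c)}
Lemma \ref{transfer} makes no use of $\dim Y=2$, and its proof is the
same for modules $E$ of any rank.
Ferrand's construction changes the first Chern class of the conormal
module, and Proposition \ref{key} changes the second.

\begin{quest}
Is there an analogue of Proposition \ref{key} for the third Chern
class? In particular, is every smooth threefold in $\C^n$ a
set-theoretic complete intersection?
\end{quest}

\end{document}
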